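\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\bT}{\mathbf T}
\newcommand{\cH}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp exceptional set estimates]{Sharp exceptional set estimates for radial projections in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A\subset\R^n$ be a Borel set with $\dim A\in(k,k+1]$, where $1\le k\le n-1$. We show that for $0<s\le k$,
\[
\dim\{x\in\R^n\mid \dim(\pi_x(A))<s\}\le\max\{2s-\dim A,\,k-1\}.
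\]
This improves the bound $k+s-\dim A$ of Bright and Gan, and it is attained for all parameters for which the exceptional set can be non-empty. For $k-1<s\le\dim A\le k$, the same estimate holds unless the exceptional set lies in a $k$-plane. Along the way we settle a conjecture of Orponen, Shmerkin and Wang: if a Frostman measure of exponent greater than $n-2$ gives no mass to hyperplanes, then its slice by almost every $2$-plane gives no mass to lines.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the set of points from which a given subset of $\R^n$ looks small.

The radial projection from $x\in\R^n$ is the map $\pi_x(y)=(y-x)/|y-x|$, and we abbreviate $\pi_x(A\setminus\{x\})$ to $\pi_x(A)$. For $V$ in the Grassmannian $G(m,n)$ of $m$-dimensional subspaces, $\pi_V$ is the orthogonal projection onto $V$. Planes are affine, and $\dim$ is Hausdorff dimension. For a Borel set $A\subset\R^n$ with $\dim A=\alpha$, put
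\[
E_s(A):=\{x\in\R^n\mid \dim(\pi_x(A))<s\}.
\]
Polar coordinates show that $E_s(A)=\emptyset$ if $s\le\alpha-1$, and clearly $E_s(A)=\R^n$ if $s>\min\{\alpha,n-1\}$. The problem is to bound $\dim E_s(A)$ in the remaining range.

Let us review what is known. For orthogonal projections, the classical exceptional set estimates are those of Kaufman \cite{Kau} and Falconer \cite{Fal}. The sharp estimate in the plane, $\max\{2s-\alpha,0\}$, is due to Ren and Wang \cite{RW}. Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo and Stull \cite{CCLLMS} then obtained the sharp estimate $\max\{2s-\alpha,\lceil s\rceil-1\}$ for projections onto hyperplanes. Up to a projective transformation, these are radial projections whose centers are confined to one hyperplane.

For unrestricted centers, Bright and Gan \cite{BG} extended the planar results of Orponen and Shmerkin \cite{OS} as follows. Here $1\le k\le n-1$.
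\begin{enumerate}[label=(\roman*)]
\item If $\alpha\in(k,k+1]$ and $0<s<k$, then $\dim (E_s(A)\setminus A)\le\max\{k+s-\alpha,0\}$.
\item If $\alpha\in(k-1,k]$, then $\dim (E_\alpha(A)\setminus A)\le k$.
\end{enumerate}
Other proofs are in \cite{OSW,BFR}. A theorem of Orponen, Shmerkin and Wang \cite{OSW}, extended to all dimensions by Ren \cite{Ren}, refines (ii): for $k-1<s\le\alpha\le k$, either $E_s(A)$ lies in a $k$-plane or $\dim E_s(A)\le s$. In the plane, Cs\"ornyei and Stull \cite{CS} improved these bounds to $\max\{2s-\alpha,0\}$, again apart from the collinear case. To our knowledge, (i) and Ren's theorem are the best available estimates for $k\ge2$.

We obtain the sharp estimate in every dimension.

\begin{theorem}\label{thm1}
Let $k\in\{1,\dots,n-1\}$, and let $A\subset\R^n$ be a Borel set of dimension $\alpha\in(k,k+1]$. For every $0<s\le k$,
\[
\dim E_s(A)\le\max\{2s-\alpha,\,k-1\}.
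\]
\end{theorem}

\begin{theorem}\label{thm2}
Let $k\in\{1,\dots,n-1\}$, and let $A\subset\R^n$ be a Borel set of dimension $\alpha\in(k-1,k]$. For every $k-1<s\le\alpha$, either
\[
\dim E_s(A)\le\max\{2s-\alpha,\,k-1\},
\]
or there is a $k$-plane $W$ with $E_s(A)\subset W$ and $\dim(A\setminus W)<\alpha$.
\end{theorem}

Theorem \ref{thm1} is strictly stronger than (i) throughout the non-trivial range $\alpha-1<s<k$. Theorem \ref{thm2} contains (ii), and it is strictly stronger than Ren's bound whenever $s<\alpha$. Both theorems are sharp. In fact, a single set is extremal for all $s$ and in all parts of space.

\begin{theorem}\label{thmsharp}
Let $n\ge2$ and $0<\alpha<n$. There is a compact set $A\subset\R^n$ of dimension $\alpha$ such that, for every $s$ with $\max\{\alpha-1,0\}<s\le\min\{\alpha,n-1\}$, the set $E_s(A)\setminus A$ is dense and
\[
\dim(E_s(A)\cap U)=\max\{2s-\alpha,\lceil s\rceil-1\}
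\]
for every non-empty open set $U\subset\R^n$.
\end{theorem}

So nothing more is gained by assuming only that the centers do not lie in a hyperplane; compare \cite[Conjecture 1.5]{LS}. In the two-set formulation of \cite{OSW}, our upper bounds read as follows.

\begin{corollary}\label{cor}
Let $k\in\{1,\dots,n-1\}$ and let $X,Y\subset\R^n$ be Borel sets. If $\dim X>k-1$ and $X$ is not contained in a $k$-plane, then
\[
\sup_{x\in X}\dim(\pi_x(Y))\ge\min\Big\{\frac{\dim X+\dim Y}{2},\,\dim Y,\,k\Big\}.
\]
\end{corollary}

The earlier lower bounds were $\min\{\dim X,\dim Y,k\}$ in \cite{Ren} and, for $\dim Y\in(k,k+1]$, $\min\{\dim X+\dim Y-k,k\}$ in \cite{BFR}. The case $n=2$ is the theorem of \cite{CS}.

We reduce to the plane by slicing with $2$-planes. This strategy was used for radial projections by Shmerkin and Wang \cite{SW} and in \cite{OSW}, and recently for visible parts in \cite{HJL}. Its known difficulty is that the slices might be carried by lines, where the planar theorem says nothing. Orponen, Shmerkin and Wang conjectured that hyperplanes are the only cause of this \cite[Conjecture 1.10]{OSW}. Ren proved his theorem by a different route. He deduced a partial result on the conjecture \cite[Corollary 1.2]{Ren}, in which one passes to subsets and assumes that the dimension of the support is close to the energy exponent. We prove the conjecture in the following form. The slices $\mu_P,\nu_P$ are defined in Section \ref{secslices}.

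\begin{theorem}\label{thmslice}
Let $n\ge3$, and let $\mu,\nu$ be compactly supported measures on $\R^n$ with finite $a$-energy for some $a>n-2$. Suppose that $\mu(H)\nu(H)=0$ for every hyperplane $H$. Then for almost every $2$-plane $P$, we have $\mu_P(\ell)\nu_P(\ell)=0$ for every line $\ell$. In particular, if $\nu$ vanishes on hyperplanes, then almost every $\nu_P$ vanishes on lines.
\end{theorem}

The proof of Theorem \ref{thmslice} is the main new argument of the paper. It rests on the Besicovitch--Federer projection theorem. A related link between atomic slices and rectifiability appears in work of Tasso \cite{Tas}, which we do not use. The only recent result that we quote is the planar Furstenberg estimate of \cite{RW}. In particular, the proofs do not depend on \cite{Ren}.

The paper is arranged as follows. Section \ref{sec2} proves Theorems \ref{thm1} and \ref{thm2} and Corollary \ref{cor}, assuming Theorem \ref{thmslice}. Section \ref{sec3}, which is independent of Section \ref{sec2}, proves Theorem \ref{thmslice}. Section \ref{sec4} proves Theorem \ref{thmsharp}.

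\subsection{Notation}
We write $\#E$ for cardinality, $|E|$ for the natural measure of $E$, and $N_r(E)$ for the open $r$-neighborhood. Balls are open. A \emph{measure} is a finite Borel measure with compact support, and $\pi\nu$ is the image of $\nu$ under a projection $\pi$.

The $a$-energy of $\nu$ is $I_a(\nu)=\iint|y-y'|^{-a}\,d\nu\, d\nu$, and $\nu$ is \emph{$a$-Frostman} if $\nu(B(y,r))\lesssim r^a$ for all balls. A Borel set of dimension greater than $a$ contains the support of a non-zero measure of finite $a$-energy. Such a measure vanishes on sets of dimension less than $a$. Splitting it according to the size of its potential writes it as a countable sum of $a$-Frostman measures.

We put $\dim\nu=\inf\{\dim Z\mid Z\text{ Borel},\ \nu(Z)>0\}$, which is $+\infty$ if $\nu=0$. This is the essential infimum of the lower local dimension of $\nu$.

\subsection{Tubes and slices}\label{secslices}
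For $x\ne y$, let $\ell_{xy}$ be the line through $x$ and $y$, and set
\[
T_r(x,y)=N_r(\ell_{xy}),\qquad D_\nu(x,y)=\liminf_{r\to0}\frac{\log\nu(T_r(x,y))}{\log r}.
\]
For $x\notin\supp\nu$, let $\nu^x$ be the sum of $\pi_x\nu$ and its antipodal image. There is $C=C(x,\nu)$ such that
\begin{equation}\label{tubecap}
\tfrac12\nu^x\big(B(\pi_x(y),r/C)\big)\le\nu(T_r(x,y))\le\nu^x\big(B(\pi_x(y),Cr)\big).
\end{equation}
Thus $D_\nu(x,y)$ is the lower local dimension of $\nu^x$ at $\pi_x(y)$, and
\begin{equation}\label{equiv}
\dim\pi_x\nu\ge\gamma\quad\Longleftrightarrow\quad D_\nu(x,y)\ge\gamma\ \text{ for $\nu$-a.e. }y.
\end{equation}

In the rest of this subsection, $n=m+2$ with $m\ge1$. Write a $2$-plane as $P=z+V^\perp$ with $V\in G(m,n)$ and $z\in V$. Let $dV$ be the invariant probability measure, and let $dP=d\cH^m(z)\,dV$. Fix a Lipschitz function $\phi\ge0$ on $[0,\infty)$ that is positive on $[0,1]$, vanishes on $[2,\infty)$, and has $\int_{\R^m}\phi(|z|)\,dz=1$. For dyadic $\rho$, define
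\[
d\nu_P^\rho(y)=\rho^{-m}\phi\big(\dist(y,P)/\rho\big)\,d\nu(y).
\]
The \emph{slice} $\nu_P$ is the weak limit of $\nu^\rho_P$ as $\rho\to0$ if the limit exists, and is $0$ otherwise. It is supported in $P\cap\supp\nu$ and is a Borel function of $P$.

Suppose $I_a(\nu)<\infty$ with $m<a<n$. We recall the standard facts from \cite[Theorem 9.7 and Chapter 10]{Mat}. For almost every $V$, the measure $\pi_V\nu$ is absolutely continuous and $\nu=\int_V\nu_{z+V^\perp}\,dz$. In particular, the choice of $\phi$ is immaterial, and for Borel $h\ge0$,
\begin{equation}\label{onepoint}
\iint h(y,P)\,d\nu_P(y)\,dP=\iint h(y,y+V^\perp)\,dV\,d\nu(y).
\end{equation}
For almost every $P$, the weak limit exists and $I_{a-m}(\nu_P)<\infty$. If $g\ge 0$ is continuous, then $P\mapsto\int g\,d\nu_P$ belongs to $L^2(dP)$. For fixed $V$ this function is the density of $\pi_V(g\nu)$, and $\int g\,d\nu^\rho_P$ is its mollification at scale $\rho$. Plancherel's theorem on each $V$ therefore gives
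\begin{equation}\label{rate}
\int\Big|\int g\,d\nu_P-\int g\,d\nu_P^\rho\Big|^2dP
\lesssim\int_{\R^n}|\widehat{g\nu}(\xi)|^2\,\frac{\min\{1,\rho|\xi|\}^2}{|\xi|^{n-m}}\,d\xi
\lesssim\rho^{a-m}I_a(g\nu).
\end{equation}

We need two lemmas. The first is a Blaschke--Petkantschin formula for measures, in the spirit of Orponen's identity for radial projections \cite{Orp}. Let $S_{xy}\cong\Sp^m$ be the unit sphere of $(x-y)^\perp$, with normalized surface measure $d\theta$, and let $P(x,y,\theta)=\ell_{xy}+\R\theta$.

\begin{lemma}\label{lemtwo}
Let $\mu,\nu$ have disjoint supports and finite $a$-energy for some $a>m$. There is $c=c(n)>0$ such that for Borel $h\ge0$,
\begin{multline}\label{twopoint}
\iiint h(x,y,P)\,d\mu_P(x)\,d\nu_P(y)\,dP\\
=c\iint|x-y|^{-m}\int_{S_{xy}}h\big(x,y,P(x,y,\theta)\big)\,d\theta\,d\mu(x)\,d\nu(y).
\end{multline}
Moreover, for $\mu$-a.e. $x$ we have the identity of measures
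\begin{equation}\label{pinned}
\int\nu_{x+V^\perp}\,dV=c\,|x-\cdot|^{-m}\nu.
\end{equation}
\end{lemma}

\begin{proof}
Both sides of \eqref{twopoint} define finite measures on triples with $P=x+V^\perp$. So we may take $h=f(x)g(y)\psi(V)$ with $f,g,\psi\ge0$ continuous. By \eqref{rate}, Cauchy--Schwarz, and \eqref{onepoint} for $\mu$, the left side is
\[
\lim_{\rho\to0}\iint f(x)g(y)\int\psi(V)\,\rho^{-m}\phi\big(|\pi_V(x-y)|/\rho\big)\,dV\,d\mu(x)\,d\nu(y).
\]
The first $m$ coordinates of a uniform point of $\Sp^{m+1}$ are uniformly distributed in the unit ball of $\R^m$. Hence $\rho^{-m}\phi(|\pi_V(x-y)|/\rho)\,dV$ has total mass $c|x-y|^{-m}$ once $2\rho\le|x-y|$. This measure is invariant under the orthogonal maps fixing $x-y$. As $\rho\to0$, it concentrates on $\{V\mid V\perp x-y\}$, where those maps act transitively. So it converges weakly to $c|x-y|^{-m}$ times the invariant probability measure on that set. Dominated convergence gives \eqref{twopoint}.

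For \eqref{pinned}, take $h=f(x)g(y)$, rewrite the left side of \eqref{twopoint} using \eqref{onepoint}, and let $g$ run through a countable dense family of continuous functions.
\end{proof}

\begin{lemma}\label{lemcircles}
Let $Z\subset\Sp^{m+1}$ be a Borel set.
\begin{enumerate}
\item For almost every $V$, we have $\dim(Z\cap V^\perp)\le\max\{\dim Z-m,0\}$.
\item If $Z$ has $\si$-finite $\cH^m$ measure, there are countably many $m$-dimensional $C^1$ submanifolds $M_i\subset\Sp^{m+1}$ such that $Z\setminus\bigcup_iM_i$ is disjoint from $V^\perp$ for almost every $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Central projection is a diffeomorphism from an open hemisphere onto $\R^{m+1}$. It turns great circles into lines and preserves null families of them. So it suffices to know the corresponding statements for lines in $\R^{m+1}$. The first follows from \cite[Theorem 7.7]{Mat}. For the second, a Borel set of finite $\cH^m$ measure becomes purely $m$-unrectifiable after countably many $C^1$ submanifolds are removed \cite[Theorems 15.6 and 15.21]{Mat}. By the Besicovitch--Federer theorem \cite[Theorem 18.1]{Mat}, what remains projects to a null set in almost every hyperplane, so almost every line misses it.
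\end{proof}

\section{Sharp estimates for radial projections}\label{sec2}

The upper bounds come from the following statement about measures.

\begin{theorem}\label{thmmeas}
Let $k\in\{1,\dots,n-1\}$ and $a,t>k-1$. Let $\mu,\nu$ be measures on $\R^n$ with disjoint supports, $I_t(\mu)<\infty$ and $I_a(\nu)<\infty$. Suppose that $\mu(W)\nu(W)=0$ for every $k$-plane $W$. Then
\[
\dim\pi_x\nu\ge\min\Big\{a,\frac{a+t}2,k\Big\}\qquad\text{for $\mu$-a.e. }x.
\]
\end{theorem}

\begin{proof}[Proof that Theorem \ref{thmmeas} implies Theorems \ref{thm1} and \ref{thm2}]
We prove the following claim.

\smallskip
$(*)$ \emph{Let $\alpha=\dim A>k-1$ and $0<s\le\min\{\alpha,k\}$. If $\dim E_s(A)>\max\{2s-\alpha,k-1\}$, then some $k$-plane $W$ satisfies $E_s(A)\subset W$ and $\dim(A\setminus W)<\alpha$.}
\smallskip

This gives Theorem \ref{thm2}. It also gives Theorem \ref{thm1}, since no such $W$ exists when $\alpha>k$.

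We make two observations. If $W$ is a $k$-plane, then $\pi_x|_W$ is locally bi-Lipschitz for $x\notin W$, so
\begin{equation}\label{offplane}
\dim\pi_x(A)\ge\dim(A\cap W)\qquad(x\notin W).
\end{equation}
If $K$ is compact, then $\{x\notin K\mid\cH^u_\infty(\pi_x(K))<\e\}$ is open for all $u,\e>0$, so the sets $E_s(K)\setminus K$ are Borel.

By countable stability of dimension, we can choose $s'\in(0,s)$, then $t$, and then $a$ with
\[
\max\{2s-\alpha,k-1\}<t<\dim E_{s'}(A),\qquad \max\{s',k-1,2s'-t\}<a<\alpha.
\]
Then $\min\{a,(a+t)/2,k\}>s'$.

Let $\nu$ be any non-zero measure with $\supp\nu\subset A$ and $I_a(\nu)<\infty$. Take disjoint compact sets $K_1,K_2\subset\supp\nu$ of positive $\nu$-measure. The two Borel sets $E_{s'}(K_i)\setminus K_i$ cover $E_{s'}(A)$. So one of them, say the first, contains the support of a non-zero measure $\mu$ with $I_t(\mu)<\infty$. The conclusion of Theorem \ref{thmmeas} fails for $\mu$ and $\nu|_{K_1}$. Hence $\nu(W)>0$ for some $k$-plane $W$.

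It follows that $\dim(A\cap W)\ge a>s'$, and so $E_{s'}(A)\subset W$ by \eqref{offplane}. Since $\dim E_{s'}(A)>k-1$, the plane $W$ is the affine span of $E_{s'}(A)$, and does not depend on $\nu$. If $\dim(A\setminus W)>a$, we could have chosen $\nu$ with $\nu(W)=0$. Therefore $\dim(A\setminus W)\le a<\alpha$. Now $\dim(A\cap W)=\alpha\ge s$, and \eqref{offplane} gives $E_s(A)\subset W$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume $\dim Y>0$. Replacing $k$ by $\min\{k,\lceil\dim Y\rceil\}$ preserves the hypotheses and the right-hand side, so we may assume $\dim Y>k-1$. If the inequality fails, choose $s$ strictly between its two sides. Then $X\subset E_s(Y)$ and $\dim X>\max\{2s-\dim Y,k-1\}$. By $(*)$, $X$ lies in a $k$-plane, a contradiction.
\end{proof}

We prove Theorem \ref{thmmeas} through two propositions, which treat $n=2$ and $n=k+1$. The hypotheses of the theorem pass to restrictions of $\mu$ and $\nu$, and its conclusion is stable under countable sums in each of $\mu$ and $\nu$. So we may always cut the measures into countably many pieces and treat each pair of non-zero pieces separately.

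\begin{proposition}\label{propplane}
Theorem \ref{thmmeas} holds for $n=2$, $k=1$.
\end{proposition}

This is a version for measures of the theorem of Cs\"ornyei and Stull \cite{CS}. We include a proof because we need the almost everywhere statement. Lemma \ref{lempos} below adapts an argument of Orponen \cite{Orp}. Lemma \ref{lemswap} and its use follow \cite{CS}, with counting in place of Kolmogorov complexity. Exchanging the roles of the two sets goes back to \cite{Liu,OS}.

Identify $(b,c)\in[0,1)^2$ with the line $\{(u,bu+c)\mid u\in\R\}$. A \emph{dyadic $\de$-tube} $\bT$ is a dyadic $\de$-square of such lines, and we also write $\bT$ for their union. A non-empty family $\mathcal P$ of dyadic $\de$-squares or tubes is a \emph{$(\de,u,C)$-set} if each dyadic $r$-square with $\de\le r\le1$ contains at most $Cr^u\#\mathcal P$ of its members.

\begin{theorem}[Ren--Wang {\cite[Theorem 4.1]{RW}}]\label{thmRW}
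Let $u\in(0,1]$, $a\in(0,2]$ and $\e>0$. There is $\eta>0$ such that the following holds for small dyadic $\de$. Let $\mathcal P$ be a $(\de,a,\de^{-\eta})$-set of squares in $[0,1)^2$. For each $p\in\mathcal P$, let $\T_p$ be a $(\de,u,\de^{-\eta})$-set of $M$ dyadic $\de$-tubes that meet $p$. Then
\[
\#\bigcup_{p\in\mathcal P}\T_p\gtrsim_\e M\de^{-\min\{a,(a+u)/2,1\}+\e}.
\]
\end{theorem}

After cutting and applying a similarity, we may assume in Proposition \ref{propplane} that $\mu$ and $\nu$ are $t$- and $a$-Frostman probability measures, supported in the discs of radius $1/100$ about $(1/4,1/2)$ and $(3/4,3/4)$. Every line joining the supports then has parameters in $[0,1)^2$. Also,
\begin{equation}\label{overlap}
\text{only $O(1)$ dyadic $\de$-tubes pass within $\de$ of both $x$ and $y$,}
\end{equation}
for any $x\in\supp\mu$ and $y\in\supp\nu$. The next two lemmas are in this setting.

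\begin{lemma}\label{lempos}
For $\mu\times\nu$-a.e. $(x,y)$, we have $D_\mu(x,y)>0$ and $D_\nu(x,y)>0$.
\end{lemma}

\begin{proof}
Put $\lambda=(\mu+\nu)/2$ and $\kappa=\min\{a,t\}$. For $0<\eta\le\kappa/20$ and $R=r^{2/3}$, consider
\[
B=\{(x,y)\in\supp\mu\times\supp\nu\mid\lambda(T_r(x,y))>r^\eta,\ \lambda(T_R(x,y))\le R^\eta\}.
\]
We claim that
\begin{equation}\label{newheavy}
(\mu\times\nu)(B)\le2r^{\eta/3}
\end{equation}
for $r\le r_*$, where $r_*$ does not depend on $\eta$.

Among the lines $\ell_{xy}$ with $(x,y)\in B$, choose a maximal family $\ell_1,\dots,\ell_N$ with $r^{3/4}$-separated parameters. For $i\ne j$, the set $N_r(\ell_i)\cap N_r(\ell_j)\cap[0,1]^2$ has diameter $O(r^{1/4})$. Its $\lambda$-measure is $O(r^{\kappa/4})$, which is at most $\frac12r^{\kappa/10}\le\frac12 r^{2\eta}$ for small $r$. Let $\Sigma=\sum_i\lambda(N_r(\ell_i))\ge Nr^\eta$. By Cauchy--Schwarz,
\[
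\Sigma^2\le\int\Big(\sum_i1_{N_r(\ell_i)}\Big)^2d\lambda\le\Sigma+\tfrac12N^2r^{2\eta}\le\Sigma+\tfrac12\Sigma^2.
\]
So $N\le2r^{-\eta}$. By maximality, the sets $N_R(\ell_i)\times N_R(\ell_i)$ cover $B$ when $r$ is small. Each has $\mu\times\nu$-measure at most $\lambda(N_R(\ell_i))^2\le r^{4\eta/3}$. This proves \eqref{newheavy}.

Only countably many lines $\ell$ have $\lambda(\ell)>0$, and each of them satisfies $(\mu\times\nu)(\ell\times\ell)=0$. Hence $\lambda(T_r(x,y))\to0$ almost everywhere. Given $\e\in(0,1/2)$, choose $r_0\le r_*$ so small that $r_0^{\kappa/20}\le\e$, and that $\lambda(T_{r_0}(x,y))\le\e$ outside a set of pairs of measure at most $\e$. Define $\eta$ by $r_0^\eta=\e$, and let $r_j=r_0^{(3/2)^j}$. By \eqref{newheavy}, outside a set of measure at most
\[
\e+2\sum_{j\ge1}\e^{(3/2)^j/3},
\]
we have $\lambda(T_{r_j}(x,y))\le r_j^\eta$ for all $j\ge0$. For these pairs, $\lambda(T_r(x,y))\le r^{2\eta/3}$ for all $r\le r_0$. Letting $\e\to0$ finishes the proof.
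\end{proof}

\begin{lemma}\label{lemswap}
For $\mu\times\nu$-a.e. $(x,y)$, the numbers $\si=D_\nu(x,y)$ and $\tau=D_\mu(x,y)$ satisfy
\[
\si\ge\min\Big\{a,\frac{a+\tau}2,1\Big\},\qquad\tau\ge\min\Big\{t,\frac{t+\si}2,1\Big\}.
\]
\end{lemma}

\begin{proof}
By symmetry we only treat the first inequality. Almost everywhere $\tau>0$ by Lemma \ref{lempos}, and $\tau\le1$ because it is the lower local dimension of a measure on the circle. Suppose the inequality fails on a set of positive measure. Then there are $u\in(0,1)$, $s<\gamma:=\min\{a,(a+u)/2,1\}$, $C_0<\infty$, and a Borel set $G\subset\supp\mu\times\supp\nu$ of positive measure on which
\begin{equation}\label{onG}
D_\nu(x,y)<s,\qquad\mu(T_r(x,y))\le C_0r^u\quad\text{for all }r>0.
\end{equation}
By the Borel--Cantelli lemma, there are arbitrarily small dyadic $\de$ for which the pairs in $G$ with $\nu(T_\de(x,y))\ge\de^s$ have measure at least $|\log\de|^{-2}$. Fix such a $\de$, and let $\gtrapprox$ hide powers of $|\log\de|$.

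Let $\bT(x,y)$ be the dyadic $\de$-tube that has $\ell_{xy}$ as one of its lines. There are $\de^{-2}$ tubes, so the pairs with $\mu(\bT(x,y))<\de^3$ have measure at most $\de$. By pigeonholing, there are $w>0$ and $G'\subset G$ with $(\mu\times\nu)(G')\gtrapprox1$ on which
\[
w\le\mu(\bT(x,y))<2w,\qquad\nu(T_\de(x,y))\ge\de^s.
\]
Let $\T=\{\bT(x,y)\mid(x,y)\in G'\}$. For $\bT\in\T$, the set $\bT\times N_\de(\bT)$ has $\mu\times\nu$-measure at least $w\de^s$. By \eqref{overlap},
\begin{equation}\label{fewtubes}
\#\T\lesssim w^{-1}\de^{-s}.
\end{equation}

By Fubini's theorem, there is a set $Y$ with $\nu(Y)\gtrapprox1$ such that $\mu\{x\mid(x,y)\in G'\}\gtrapprox1$ for $y\in Y$. For these $y$, put $\T_y=\{\bT(x,y)\mid(x,y)\in G'\}$. Then $M:=\min_{y\in Y}\#\T_y\gtrapprox w^{-1}$.

Consider the tubes of $\T_y$ in one dyadic $r$-square of parameters, and suppose $\bT(x,y)$ is among them, where $(x,y)\in G'$. Inside $[0,1]^2$ they all lie in $T_{Cr}(x,y)$, and by \eqref{overlap} they have bounded overlap on $\supp\mu$. By \eqref{onG}, there are $O(r^u/w)$ of them. Thus any $M$ tubes of $\T_y$ form a $(\de,u,|\log\de|^{O(1)})$-set.

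Since $\nu$ is $a$-Frostman, $\cH^a_\infty(Y)\gtrapprox1$. By the discrete Frostman lemma \cite[Proposition A.1]{FO}, the dyadic $\de$-squares meeting $Y$ contain a $(\de,a,O(1/\cH^a_\infty(Y)))$-set. Theorem \ref{thmRW} with $\e=(\gamma-s)/2$ now gives $\#\T\gtrapprox w^{-1}\de^{-s-\e}$. For small $\de$ this contradicts \eqref{fewtubes}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propplane}]
Take $(x,y)$ as in Lemma \ref{lemswap}, and suppose that $\si<\min\{a,(a+t)/2,1\}$. The first inequality forces $\tau\le2\si-a<\min\{t,\si\}$, while the second gives $\tau\ge\min\{t,\si\}$. This is impossible, and \eqref{equiv} completes the proof.
\end{proof}

\begin{proposition}\label{propcodim}
Theorem \ref{thmmeas} holds for $n=k+1$.
\end{proposition}

\begin{proof}
We may assume $m:=k-1\ge1$. Put $\gamma=\min\{a,(a+t)/2,k\}>m$. For almost every $P$, the slices $\mu_P$ and $\nu_P$ have disjoint supports and finite energies of orders $t-m$ and $a-m$. By Theorem \ref{thmslice}, no line has positive measure for both. Proposition \ref{propplane}, applied in $P$, gives
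\[
\dim\pi_x\nu_P\ge\min\Big\{a-m,\frac{a+t}2-m,1\Big\}=\gamma-m\qquad\text{for $\mu_P$-a.e. }x.
\]
By \eqref{equiv}, this is a Borel condition on $(x,P)$. So \eqref{onepoint} shows that $\mu$-a.e. $x$ satisfies
\[
\dim\pi_x\nu_{x+V^\perp}\ge\gamma-m\qquad\text{for a.e. }V.
\]
Fix such an $x$ for which \eqref{pinned} also holds, and let $Z\subset\Sp^{n-1}$ be a Borel set with $\dim Z<\gamma$. By Lemma \ref{lemcircles}(1), $\dim(Z\cap V^\perp)<\gamma-m$ for almost every $V$. Hence $\nu_{x+V^\perp}(\pi_x^{-1}(Z))=0$ for almost every $V$, and \eqref{pinned} gives $\nu(\pi_x^{-1}(Z))=0$. Thus $\dim\pi_x\nu\ge\gamma$.
\end{proof}

The general case follows by projecting to a $(k+1)$-dimensional subspace, as in \cite{BG}.

\begin{proof}[Proof of Theorem \ref{thmmeas}]
Let $\gamma=\min\{a,(a+t)/2,k\}$. If one of $a,t$ is at least $k+1$, then $(a+t)/2>k$, and this stays true when that exponent is lowered to slightly below $k+1$. So we may assume $a,t<k+1$ without changing $\gamma$. After cutting, we may assume that the supports are small compared with the distance between them. Then $\pi_U\mu$ and $\pi_U\nu$ have disjoint supports for all $U$ in a non-empty open subset of $G(k+1,n)$. For almost every $U$, the energies $I_t(\pi_U\mu)$ and $I_a(\pi_U\nu)$ are finite \cite[Chapter 9]{Mat}.

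Both measures vanish on $(k-1)$-planes. So $\mu^{k+1}$-a.e. tuple $(x_0,\dots,x_k)$ spans a $k$-plane, and only countably many $k$-planes have positive $\nu$-measure. By hypothesis, the latter planes are $\mu$-null. Hence $\mu^{k+1}\times\nu$-a.e. tuple $(x_0,\dots,x_k,y)$ is affinely independent. Each such tuple stays independent under almost every $\pi_U$. By Fubini's theorem, for almost every $U$, almost every projected tuple is independent. For these $U$, no $k$-plane in $U$ has positive measure for both $\pi_U\mu$ and $\pi_U\nu$.

Fix $U$ with all these properties. Since $\pi_U(T_r(x,y))\subset T_r(\pi_Ux,\pi_Uy)$, Proposition \ref{propcodim} and \eqref{equiv} give
\[
D_\nu(x,y)\ge D_{\pi_U\nu}(\pi_Ux,\pi_Uy)\ge\gamma
\]
for $\mu\times\nu$-a.e. $(x,y)$. One more use of \eqref{equiv} finishes the proof.
\end{proof}

\section{The Orponen--Shmerkin--Wang conjecture on slices}\label{sec3}

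We turn to Theorem \ref{thmslice}. Write $n=m+2$. We may assume $m<a<n$.

We may also assume that $\mu$ and $\nu$ have disjoint supports. Indeed, take countably many pairs $(f,g)$ of non-negative continuous functions with disjoint supports, such that the sets $\{f>0\}\times\{g>0\}$ cover the complement of the diagonal. For almost every $P$, the slices have no atoms, and $(f\mu)_P=f\mu_P$, $(g\nu)_P=g\nu_P$. If $\mu_P(\ell)\nu_P(\ell)>0$ for such a $P$, then $(f\mu)_P(\ell)(g\nu)_P(\ell)>0$ for one of the pairs.

Under these assumptions, we split the theorem into two propositions.

\begin{proposition}\label{propdensity}
For $\mu\times\nu$-a.e. $(x,y)$,
\begin{equation}\label{zerodensity}
\lim_{r\to0}r^{-m}\nu(T_r(x,y))=0.
\end{equation}
\end{proposition}

\begin{proposition}\label{propatom}
For $\mu\times\nu$-a.e. $(x,y)$ satisfying \eqref{zerodensity}, we have $\nu_{P(x,y,\theta)}(\ell_{xy})=0$ for almost every $\theta\in S_{xy}$.
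\end{proposition}

\begin{proof}[Proof that Propositions \ref{propdensity} and \ref{propatom} imply Theorem \ref{thmslice}]
Apply \eqref{twopoint} with $h(x,y,P)=\nu_P(\ell_{xy})$. The right side vanishes, so $\iint\nu_P(\ell_{xy})\,d\mu_P(x)\,d\nu_P(y)=0$ for almost every $P$. For every line $\ell$, this double integral is at least $\mu_P(\ell)\nu_P(\ell)^2$.
\end{proof}

\subsection{Proof of Proposition \ref{propdensity}}
We show that where \eqref{zerodensity} fails, $\nu$ has a tangent hyperplane at $y$ which passes through $x$.

We first define the tangent hyperplanes. By a \emph{hypersurface} we mean an embedded $C^1$ submanifold of $\R^n$ of dimension $n-1$. Choose hypersurfaces $\Sigma_1,\Sigma_2,\dots$ whose union $\Sigma_*$ has the largest $\nu$-measure among all countable unions of hypersurfaces. For $y\in\Sigma_*$, let $H_y$ be the affine tangent hyperplane at $y$ of the first $\Sigma_i$ containing $y$. This is a Borel function of $y$.

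Let $\Sigma$ be any hypersurface. By maximality, $\nu(\Sigma\setminus\Sigma_*)=0$. The points of $\Sigma\cap\Sigma_i$ at which the two tangent hyperplanes differ form a $C^1$ manifold of dimension $m<a$, which is $\nu$-null. Therefore
\begin{equation}\label{tangent}
\text{for $\nu$-a.e. $y\in\Sigma$, we have $y\in\Sigma_*$ and $H_y$ is tangent to $\Sigma$ at $y$.}
\end{equation}

Let $G\subset\supp\mu\times\supp\nu$ be the Borel set where \eqref{zerodensity} fails, and let $G_x=\{y\mid(x,y)\in G\}$. Fix $x\in\supp\mu$ satisfying \eqref{pinned}. By \eqref{tubecap}, $\pi_x(G_x)$ is contained in
\[
Z=\Big\{e\in\Sp^{n-1}\;\Big|\;\limsup_{r\to0}r^{-m}\nu^x(B(e,r))>0\Big\}.
\]
Since $\nu^x$ is finite, this Borel set has $\si$-finite $\cH^m$ measure \cite[Theorem 6.9]{Mat}. Let $M_i$ be the manifolds given by Lemma \ref{lemcircles}(2), and put $Z'=Z\setminus\bigcup_iM_i$. For almost every $V$, the plane $x+V^\perp$ misses $\pi_x^{-1}(Z')$. So $\nu(\pi_x^{-1}(Z'))=0$ by \eqref{pinned}.

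Thus $\nu$-almost all of $G_x$ is covered by the cones $\pi_x^{-1}(M_i)$. Each cone is a hypersurface, and all of its tangent hyperplanes contain $x$. By \eqref{tangent}, $\nu$-a.e. $y\in G_x$ satisfies $y\in\Sigma_*$ and $x\in H_y$. Fubini's theorem gives
\[
(\mu\times\nu)(G)\le\int_{\Sigma_*}\mu(H_y)\,d\nu(y).
\]
Since $\mu$ vanishes on $m$-planes, only countably many hyperplanes have positive $\mu$-measure. Their union is $\nu$-null by hypothesis. As $y\in H_y$, the integrand vanishes outside that union. Hence $(\mu\times\nu)(G)=0$. \qed

\subsection{Proof of Proposition \ref{propatom}}
The mass of $\nu_P^\rho$ near a line comes from about $|\log\rho|$ dyadic distances to the line. Condition \eqref{zerodensity} controls each distance separately, but it does not control the sum. We use the power gain in \eqref{rate} to make the sum converge.

\medskip
\noindent\emph{Step 1: a regular set of directions.}
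Put $\e=(a-m)/4<1$ and
\[
F(P)=\nu_P(\R^n),\qquad F_j(P)=\nu_P^{2^{-j}}(\R^n),\qquad B_j=\{P\mid|F_{j+1}(P)-F_j(P)|>2^{-\e j}\}.
\]
By \eqref{rate}, $\|F-F_j\|_2\lesssim2^{-2\e j}$, and so $|B_j|\lesssim2^{-2\e j}$. Since $\|F_i\|_\infty\lesssim2^{mi}$, we have for every $i\ge0$
\[
\|F1_{B_j}\|_2\lesssim2^{-2\e i}+2^{mi-\e j}.
\]
With $i=\lfloor\e j/(2m)\rfloor$, this is $O(2^{-2\beta j})$ for some $\beta>0$. By Cauchy--Schwarz,
\[
\int_{B_j}\mu_P(\R^n)\,\nu_P(\R^n)\,dP\lesssim2^{-2\beta j}.
\]
Now apply \eqref{twopoint} with $h=\sum_{j\ge0}2^{\beta j}1_{B_j}(P)$. For almost every $(x,y)$, we obtain
\begin{equation}\label{badtheta}
|\{\theta\in S_{xy}\mid P(x,y,\theta)\in B_j\}|\lesssim_{x,y}2^{-\beta j}\qquad(j\ge0).
\end{equation}

Fix $(x,y)$ satisfying \eqref{zerodensity} and \eqref{badtheta}. From now on, constants may depend on $x$ and $y$. Write $\ell=\ell_{xy}$, $P_\theta=P(x,y,\theta)$ and $S=S_{xy}$, and give $S$ the geodesic metric. Let $\lambda$ be the image of $\nu$ under $v\mapsto\pi_{(x-y)^\perp}(v-x)$. If $v$ is sent to $w$, then $\dist(v,\ell)=|w|$ and $\dist(v,P_\theta)=\dist(w,\R\theta)$. By \eqref{zerodensity},
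\[
\omega(R):=\sup_{r\le R}r^{-m}\lambda(B(0,r))\to0\qquad(R\to0).
\]

For each $j$, cover $S$ by boundedly overlapping open caps of radius $2^{-(m+2)j}$. Let $\Omega_j$ be the union of those caps that contain a point $\theta$ with $|F_{j+1}(P_\theta)-F_j(P_\theta)|>2\cdot2^{-\e j}$. The function $\theta\mapsto F_j(P_\theta)$ has Lipschitz constant $O(2^{(m+1)j})$, so $F_{j+1}-F_j$ varies by $O(2^{-j})$ on each cap. For large $j$, it follows that $P_\theta\in B_j$ for all $\theta\in\Omega_j$. Hence $|\Omega_j|\lesssim2^{-\beta j}$. The compact set
\[
\Theta=S\setminus\bigcup_{j\ge J}\Omega_j
\]
therefore satisfies $|S\setminus\Theta|\to0$ as $J\to\infty$. It suffices to fix a large $J$ and show that
\begin{equation}\label{goal}
\int_\Theta\nu_{P_\theta}(\ell)\,d\theta=0.
\end{equation}
Constants may now depend on $J$ as well.

We record two properties of $\Theta$. By telescoping, $F_j(P_\theta)\lesssim1$ for all $\theta\in\Theta$ and $j\ge J$. Thus
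\begin{equation}\label{maximal}
\lambda\{w\mid\dist(w,\R\theta)\le\rho\}\lesssim\rho^m\qquad(\theta\in\Theta,\ \rho>0).
\end{equation}
Next, if a point in one of the caps of $\Omega_j$, $j\ge J$, is within $h$ of $\Theta$, then it is within $h$ of the boundary of that cap. So for some $b>0$ and all $h>0$,
\begin{equation}\label{boundary}
|N_h(\Theta)\setminus\Theta|\lesssim\sum_{j\ge J}\min\{2^{-\beta j},2^{(m+2)j}h\}\lesssim h^b.
\end{equation}

\medskip
\noindent\emph{Step 2: the angular measures.}
For dyadic $r$, let $A_r=\{w\mid r/2\le|w|<r\}$. Let $\kappa_r$ be the sum of the images of $r^{-m}\lambda|_{A_r}$ under the two maps $w\mapsto\pm w/|w|$. It is a measure on $S$, and for all $\theta\in S$ and $\rho>0$,
\begin{equation}\label{compare}
\tfrac12\kappa_r(B(\theta,\rho/r))\le r^{-m}\lambda\{w\in A_r\mid\dist(w,\R\theta)\le\rho\}\le\kappa_r(B(\theta,4\rho/r)).
\end{equation}
The annuli are disjoint, so \eqref{maximal} gives
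\begin{equation}\label{sumr}
\sum_r(\rho/r)^{-m}\kappa_r(B(\theta,\rho/r))\lesssim1\qquad(\theta\in\Theta,\ \rho>0).
\end{equation}
In particular, uniformly in $r$,
\begin{equation}\label{growth}
\kappa_r(B(\theta,h))\lesssim h^m\qquad(\theta\in\Theta,\ h>0).
\end{equation}
Hence each $\kappa_r|_\Theta$ is absolutely continuous. Let $\rho\to0$ in \eqref{sumr}. By Lebesgue differentiation and Fatou's lemma, the sum of the densities of these measures is $O(1)$ almost everywhere on $\Theta$. Therefore
\begin{equation}\label{inside}
\sum_r\kappa_r(\Theta)<\infty.
\end{equation}

We also need to bound $\kappa_r$ just outside $\Theta$. For $e\in N_h(\Theta)\setminus\Theta$, let $d_e=\dist(e,\Theta)>0$. The caps $B(e,d_e)$ lie in $N_{2h}(\Theta)\setminus\Theta$. Choose a disjoint subfamily whose fivefold enlargements cover $N_h(\Theta)\setminus\Theta$. Each enlargement lies in a cap of radius $6d_e$ centered in $\Theta$. By \eqref{growth} and \eqref{boundary}, summing over the subfamily,
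\[
\kappa_r(N_h(\Theta)\setminus\Theta)\lesssim\sum_e d_e^m\lesssim|N_{2h}(\Theta)\setminus\Theta|\lesssim h^b.
\]
If $r\le R$, we also have $\kappa_r(S)\le2\omega(R)$. The geometric mean of the two bounds gives
\begin{equation}\label{outside}
\kappa_r(N_h(\Theta)\setminus\Theta)\lesssim\omega(R)^{1/2}h^{b/2}\qquad(r\le R).
\end{equation}

\medskip
\noindent\emph{Step 3: summing over the distances.}
For dyadic $\rho<R$, set
\[
\Lambda_{\rho,R}(\theta)=\rho^{-m}\lambda\{w\in B(0,R)\mid\dist(w,\R\theta)\le\rho\}.
\]
Since $N_R(\ell)$ is open, the definition of the slices gives
\[
\nu_{P_\theta}(\ell)\le\liminf_{\rho\to0}\nu^\rho_{P_\theta}(N_R(\ell))\lesssim\liminf_{\rho\to0}\Lambda_{\rho,R}(\theta).
\]
Split $B(0,R)$ into $B(0,\rho)$ and the annuli $A_r$ with $\rho<r\le R$. By \eqref{compare}, Fubini's theorem and \eqref{outside},
\begin{align*}
\int_\Theta\Lambda_{\rho,R}(\theta)\,d\theta
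&\le\omega(R)+\sum_{\rho<r\le R}(\rho/r)^{-m}\int_\Theta\kappa_r(B(\theta,4\rho/r))\,d\theta\\
&\lesssim\omega(R)+\sum_{\rho<r\le R}\kappa_r(N_{4\rho/r}(\Theta))\\
&\lesssim\omega(R)+\sum_{r\le R}\kappa_r(\Theta)+\omega(R)^{1/2}\sum_{r>\rho}(\rho/r)^{b/2}.
\end{align*}
The last sum is $O(1)$. By Fatou's lemma,
\[
\int_\Theta\nu_{P_\theta}(\ell)\,d\theta\lesssim\omega(R)+\omega(R)^{1/2}+\sum_{r\le R}\kappa_r(\Theta).
\]
As $R\to0$, the right side tends to $0$ by \eqref{inside}. This proves \eqref{goal}. \qed

\section{Sharpness of the estimates}\label{sec4}

Finally, we prove Theorem \ref{thmsharp}. The building block is the lattice example of Kaufman and Mattila \cite{KM} for orthogonal projections, multiplied by $\R^{k-1}$. We use different projective images of it at widely separated scales.

We need the mass transference principle of Beresnevich and Velani \cite{BV} on the line: \emph{if $0<u<1$, $r_i\to0$, and $\limsup_iB(c_i,r_i^u)$ has full Lebesgue measure in $\R$, then $\limsup_iB(c_i,r_i)$ has infinite $\cH^u$ measure in every interval.}

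\subsection{The construction}
For each $k\in\{1,\dots,n-1\}$ such that $a:=\alpha-k+1$ lies in $(0,2)$, define two vectors in $[0,1]^n$ with coordinate sum $\alpha$:
\begin{align*}
\mathbf b_k&=(a/2,\ a/2,\ \underbrace{1,\dots,1}_{k-1},0,\dots,0),\\
\mathbf b_k'&=(\min\{a,1\},\ \max\{a-1,0\},\ \underbrace{1,\dots,1}_{k-1},0,\dots,0).
\end{align*}
Let $\mathcal B$ be the finite, non-empty set of all these vectors. For $\mathbf b=(b_1,\dots,b_n)\in\mathcal B$ and small $\de$, put $L=|\log\de|$, $h_l=\min\{\de^{b_l},1/L\}$, and
\[
f_{\mathbf b,\de}(u)=\prod_{l=1}^n\Big(\frac{h_l}\de\sum_{i\in\Z}\max\Big\{0,1-\frac{|u_l-ih_l|}\de\Big\}\Big).
\]
The $l$-th factor has period $h_l$ and mean $1$. Its integral over an interval of length $r\le1$ is $O(rh_l/\de)$ if $r\le\de$, is $O(h_l)$ if $\de\le r\le h_l$, and is $O(r)$ if $r\ge h_l$. In each case it is $O(r^{b_l})$. So $f_{\mathbf b,\de}\,du$ gives mass $O(r^\alpha)$ to balls of radius $r\le1$, uniformly in $\de$, and it converges weakly to Lebesgue measure as $\de\to0$.

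For $z\in\mathbb Q^n$, let $H_z=\{y\mid y_1=z_1\}$, and define a diffeomorphism from $\R^n\setminus H_z$ onto $\{u_1\ne0\}$ by
\[
\Phi_z(y)=\frac{(1,\,y_2-z_2,\dots,y_n-z_n)}{y_1-z_1}.
\]
Let $(z^j,\mathbf b^j)_{j\ge1}$ be a sequence in which every element of $\mathbb Q^n\times\mathcal B$ occurs infinitely often, and put $\beta_i=\alpha i/(i+1)$.

Start with a continuous, compactly supported function $g_0\ge0$ of integral $1$. Suppose $g_{j-1}$ has been defined and $\int g_{j-1}>1/2$. Choose a continuous function $0\le\chi_j\le1$ that vanishes near $H_{z^j}$ and has $\int\chi_jg_{j-1}>1/2$. Set
\[
g_j=\chi_j\,g_{j-1}\cdot(f_{\mathbf b^j,\de_j}\circ\Phi_{z^j}).
\]
As $\de_j\to0$, the measures $g_j\,dy$ converge weakly to $\chi_jg_{j-1}\,dy$, and they are $\alpha$-Frostman with a constant independent of $\de_j$. Hence their $\beta$-energies converge for each $\beta<\alpha$. We can therefore choose $\de_j<2^{-j}$ so small that:
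\begin{enumerate}[label=(\alph*)]
\item $\int g_j>1/2$, and $I_{\beta_i}(g_j)\le I_{\beta_i}(g_{j-1})+2^{-j}$ for $1\le i\le j$;
\item on $\supp(\chi_jg_{j-1})$, the map $\Phi_{z^j}$ is bounded by $|\log\de_j|$ and is bi-Lipschitz with constant $|\log\de_j|$.
\end{enumerate}

Let $A=\bigcap_j\supp g_j$. It misses every $H_z$. By (a), a weak subsequential limit of $g_j\,dy$ is a non-zero measure on $A$ with all $\beta_i$-energies finite. So $\dim A\ge\alpha$. With the parameters $z,\de,L,h_l$ of stage $j$, every $u\in\Phi_z(A)$ satisfies
\begin{equation}\label{lattice}
|u|\le L,\qquad\dist(u_l,h_l\Z)\le\de\quad(1\le l\le n).
\end{equation}
Together with (b), this covers $A$ by $L^{O(1)}\de^{-\alpha}$ balls of radius $\de$. Hence $\dim A=\alpha$.

\subsection{Proof of Theorem \ref{thmsharp}}
Given $s$ and $U$, let $k=\lceil s\rceil$. Then $1\le k\le n-1$ and $a=\alpha-k+1\in(0,2)$. Fix $z\in U\cap\mathbb Q^n$, and consider the centers
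\[
x=z+\xi,\qquad\xi=(0,\theta,w,0,\dots,0),\quad\theta\in[-1,1],\ w\in[-1,1]^{k-1}.
\]
They lie in $H_z$, hence outside $A$. For $y\in A$ and $u=\Phi_z(y)$,
\[
y-x=(y_1-z_1)\,(1,\,u_2-\xi_2u_1,\dots,u_n-\xi_nu_1).
\]
Thus $\pi_x(A)$ is covered by two Lipschitz images of the set
\[
\{(u_l-\xi_lu_1)_{l=2}^n\mid u\in\Phi_z(A)\}.
\]

Consider a stage $j$ with $z^j=z$ and $\mathbf b^j\in\{\mathbf b_k,\mathbf b_k'\}$. We count the values of these coordinates at resolution $\de=\de_j$, using \eqref{lattice}. Each coordinate with $3\le l\le k+1$ takes $O(L/\de)$ values, and each coordinate with $l>k+1$ takes $O(L^2)$ values. It remains to count the values of $u_2-\theta u_1$.

First take $\theta=0$ and use the stages with $\mathbf b^j=\mathbf b'_k$. There are $O(L^2\de^{-\max\{a-1,0\}})$ values, so
\[
\dim\pi_x(A)\le\max\{\alpha-1,k-1\}<s.
\]
Hence $(E_s(A)\setminus A)\cap U$ is non-empty and has dimension at least $k-1$.

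Now suppose $2s-\alpha>k-1$, and let $0<t<2s-\alpha-(k-1)$. Note that $t<1$. Use the stages with $(z^j,\mathbf b^j)=(z,\mathbf b_k)$, at which $h_1=h_2$, and put $Q_j=\de_j^{-t/2}$. Let $J_t$ be the set of $\theta\in\R$ such that, for infinitely many of these $j$, there is a fraction $p/q\in[-j,j]$ with
\[
1\le q\le Q_j,\qquad|\theta-p/q|<\de_j.
\]
For $\theta\in J_t\cap[-1,1]$ and such a $j$, the number $u_2-\theta u_1$ has size $O(L)$ and lies within $O(L\de)$ of $(h_1/q)\Z$. So it takes $O(L^3\de^{-(a+t)/2})$ values, and
\[
\dim\pi_x(A)\le k-1+\frac{a+t}2=\frac{\alpha+t+k-1}2<s.
\]

We claim that $J_t$ has dimension at least $t$ in every interval. Let $0<t'<t$, and write $\de_j^{t'}=Q_j^{-2+\eta}$ with $\eta>0$. By Dirichlet's theorem, every $\theta$ satisfies $|\theta-p/q|<1/(qQ_j)$ for some $1\le q\le Q_j$. In a fixed bounded interval, the $\theta$ for which this happens with $q\le Q_j^{1-\eta}$ have measure $O(Q_j^{-\eta})$. All other $\theta$ satisfy $|\theta-p/q|<\de_j^{t'}$. So the limsup of the balls $B(p/q,\de_j^{t'})$ has full measure. The claim follows from the mass transference principle on letting $t'\to t$.

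Letting $\theta\in J_t$ and $w$ range over a small neighborhood of the origin, we get $\dim(E_s(A)\cap U)\ge t+k-1$. Altogether,
\[
\dim(E_s(A)\cap U)\ge\max\{2s-\alpha,k-1\}.
\]
Since $E_s(A)$ is dense, it does not lie in a $k$-plane. The reverse inequality therefore follows from Theorem \ref{thm1} if $\alpha>k$, and from Theorem \ref{thm2} if $\alpha\le k$. \qed

\end{document}
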